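\documentclass[reqno,centertags,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark} \newtheorem{remark}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sZ}{{\mathcal Z}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Mass-critical well-posedness on irrational tori]{Strichartz estimates and mass-critical well-posedness on irrational tori in two dimensions}
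\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that for every initial datum in the critical space $L^2$ the cubic nonlinear Schr\"odinger equation is locally well-posed on almost every flat two-dimensional torus, and globally well-posed if the mass is small. Regularity with respect to the shape of the torus takes the place of regularity in space. We also prove the endpoint $L^4$ Strichartz estimate with the optimal loss $(\log N)^{1/4}$ on every flat two-dimensional torus. This extends the estimate of Herr--Kwak to irrational tori and improves recent work of Wang--Xiong.
\end{abstract}

\subjclass[2020]{Primary 35Q55; Secondary 35B33, 42B37}

\maketitle

\section{Introduction}\label{sect:intro}
\noindent
This paper establishes a critical well-posedness theory for the cubic nonlinear Schr\"odinger equation (NLS) on two-dimensional irrational tori. A linear change of variables turns the problem on any flat torus into
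\begin{equation}\label{eq:nls}
   \left\{
     \begin{array}{rcl}
       i\partial_t u+\Delta_Q u &=& \pm|u|^{2}u  \\
       u|_{t=0} &=& \phi \in L^2(\T^2),
     \end{array}
   \right.
\end{equation}
where $\T^2=\R^2/(2\pi\Z)^2$ and $\widehat{\Delta_Qf}(k)=-Q(k)\widehat f(k)$ for a positive definite quadratic form $Q$. These forms make up an open cone $\sP$ in the space $\sM\cong\R^3$ of real symmetric matrices. ``Almost every torus'' refers to Lebesgue measure on $\sP$.

\medskip

For the nonlinearity $|u|^{2k}u$ in dimension $d$, scaling singles out the Sobolev index $s_c=\frac d2-\frac1k$. In our case $s_c=0$, which is the level of the conserved mass $\|u(t)\|_{L^2}^2$. For this reason \eqref{eq:nls} is called mass-critical.

\medskip

When $s_c>0$, critical well-posedness on tori is well understood. The first result is due to Herr--Tataru--Tzvetkov \cite{HTT11}. Irrational tori were treated by Guo--Oh--Wang \cite{GOW14} and by Strunk \cite{S14}, who reached $k\geq3$ for $d=2$ and $k=2$ for $d=3$. The remaining cases were obtained after the decoupling theorem of Bourgain--Demeter \cite{BD15}, see \cite{KV16,KK26}.

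For $s_c=0$ the problem has been open since Bourgain \cite{B93} proved local well-posedness in $H^s(\T^2)$, $s>0$. The scale-invariant $L^4$ estimate is false, and the flow map is not smooth in $L^2$, on the square torus and on almost every rectangular torus \cite{TT01,K14}. On the square torus Herr--Kwak \cite{HK24,HK25} showed that the exact loss at frequency $N$ is $(\log N)^{1/4}$. They proved global well-posedness for every $s>0$, and they showed that the flow map is not uniformly continuous in $L^2$. Their estimate was extended to integral diagonal forms in \cite{LSW26}. For irrational rectangular tori Wang--Xiong \cite{WX26} obtained the loss $(\log N)^{1/2}$ and left the optimal exponent open. We are not aware of any construction of solutions to \eqref{eq:nls} for general $L^2$ data.

\medskip

Our approach is to solve \eqref{eq:nls} for all $Q$ at once. Averaging the nonlinearity over a set of tori of diameter $1/P$ gives an equation that can be solved in $L^2$, with a loss of $\log P$ in place of $\log N$. We then show that the part of the nonlinearity which oscillates in $Q$ with frequency $P$ is small in the mean when it acts on functions that vary more slowly in $Q$. This lets us send $P\to\infty$, excluding a small set of tori at each step.

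\begin{theorem}\label{thm:wp}
  Let $\sK\subset\sP$ be a compact cube, and take either sign in \eqref{eq:nls}.
  \begin{enumerate}
  \item Let $\phi\in L^2(\T^2)$ and $\varepsilon>0$. There are $T>0$, a set $E\subseteq\sK$ with $|\sK\setminus E|<\varepsilon$, and for each $Q\in E$ a solution
\[
   u_Q\in C([0,T],L^2(\T^2))\cap L^4([0,T]\times\T^2)
\]
  of \eqref{eq:nls} which conserves mass and has the following property. For every sequence of smooth $\phi_m\to\phi$ in $L^2$, the classical solutions with data $\phi_m$ converge to $u_Q$ in $C([0,T],L^2)$, in measure with respect to $Q\in E$.
  \item There is $\varepsilon_0=\varepsilon_0(\sK)>0$ such that for $\|\phi\|_{L^2}\leq\varepsilon_0$ one can take any $T>0$ and $|\sK\setminus E|=0$. On this ball the map $\phi\mapsto(u_Q)_{Q\in\sK}$ is uniformly continuous from $L^2(\T^2)$ to $L^2\bigl(\sK,C([0,T],L^2)\bigr)$.
  \end{enumerate}
\end{theorem}

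Part of the assertion in (i) is that the classical solutions exist up to time $T$, except for a set of $Q\in E$ whose measure tends to zero. The convergence determines $u_Q$ for almost every $Q$. Note that the exceptional set of tori depends on $\phi$. Thus the theorem makes no claim about an individual torus, nor about the null set of rectangular tori.

The deterministic ingredient holds for every torus.

\begin{theorem}\label{thm:str}
  Let $Q\in\sP$ and $N\geq2$, and let $\widehat f$ be supported in a ball of radius $N$. Then for every interval $I$
\[
   \|e^{it\Delta_Q}f\|_{L^4(I\times\T^2)}\lesssim\bigl(1+|I|\log N\bigr)^{\frac14}\|f\|_{L^2(\T^2)},
\]
  with a constant that is locally uniform in $Q$.
\end{theorem}

The square torus shows that this cannot be improved. In contrast to \cite{HK24,WX26}, the proof uses no incidence geometry. From \cite{WX26} we take the idea of localizing by a Cauchy--Schwarz inequality that loses no constant. The new point is that this can be done for all nearly rectangular interactions, once their orientation is fixed up to $1/\log N$. We also draw on the counting argument of \cite{TT01}. Averaging over both shape parameters of the torus was used by Sarnak \cite{Sa97} for the pair correlation of eigenvalues.

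\medskip

Section~\ref{sect:notation} fixes the notation. Estimates on a fixed torus, including Theorem~\ref{thm:str}, are proved in Section~\ref{sect:fixed}, and estimates in the mean over tori in Section~\ref{sect:variable}. Theorem~\ref{thm:wp} is proved in Section~\ref{sect:nonlinear}.

\section{Notation}\label{sect:notation}
\noindent
Implicit constants may depend on $\sK$. A form, or a set of forms, is \emph{admissible} if it lies in a fixed compact neighborhood of $\sK$ in $\sP$. We enlarge this neighborhood finitely many times without comment. Mean values are denoted by $\avg$. The measure on $\T^2$ is normalized, a function on $\T^2$ is identified with its sequence of Fourier coefficients, and $\|\cdot\|$ is the $\ell^2$ norm. For $\sA\subseteq\Z^2$, $P_\sA$ is the Fourier projection onto $\sA$. A \emph{sector of aperture $\delta$} consists of the nonzero vectors whose unoriented direction lies in an arc of length $\delta$.

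For a convex set $B\subset\R^2$ we use the standard bounds
\begin{equation}\label{eq:convex}
  \begin{aligned}
   \#(B\cap\Z^2)&\lesssim1+\diam B+|B|,\\
   \#(B\cap\Z^2)&\lesssim|B|\quad\text{if $B\cap\Z^2$ is not collinear.}
  \end{aligned}
\end{equation}

For $f\colon\Z^2\to[0,\infty)$ let
\[
   \Pi_f(a,b):=\sum_{k\in\Z^2}f(k)f(k+a)f(k+a+b)f(k+b).
\]
A similar sum with four different nonnegative functions is bounded by $\Pi_f$, where $f$ is their sum. We have $\Pi_f(a,b)=\Pi_f(b,a)\leq\Pi_f(a,0)$ and $\sum_a\Pi_f(a,0)=\|f\|^4$. Hence, for any set $\sZ$ of pairs,
\begin{equation}\label{eq:schur}
   \sum_{(a,b)\in\sZ}\Pi_f(a,b)\leq\|f\|^4\,\sup_a\#\{b:(a,b)\in\sZ\}.
\end{equation}
Let $Q(a,b)$ be the bilinear form of $Q$. We write $\Sigma_J[\,\cdots]$ for the sum of $\Pi_f(a,b)$ over the pairs with $|Q(a,b)|\leq J$ that satisfy the conditions in brackets.

If $F,G\geq0$, $x$ is a real function and $B_J(F,G):=\sum_{|x(k)-x(k')|\leq J}F(k)G(k')$, then for $0<\delta\leq1$
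\begin{equation}\label{eq:blocks}
   B_J(F,G)^2\lesssim B_J(F,F)B_J(G,G),\qquad B_J(F,F)\lesssim\delta^{-1}B_{\delta J}(F,F).
\end{equation}
To see this, cut the range of $x$ into intervals of length $J$, respectively $\delta J$, and use Cauchy--Schwarz.

For $M\in\sM$ let $U(M)$ be the multiplier $e^{-iM(k)}$, so that $e^{it\Delta_Q}=U(tQ)$. To a pair $(a,b)$ we attach $X=ab^{\mathsf T}+ba^{\mathsf T}\in\sM$. Then $\langle M,X\rangle=2M(a,b)$ and $|a||b|\leq|X|\leq2|a||b|$. With $F_a(k)=\overline{f_1(k)}f_2(k+a)$, Plancherel's theorem gives
\[
   \Phi(M):=\bigl\|P_\sA\bigl(\overline{U(M)f_1}\,U(M)f_2\bigr)\bigr\|^2
   =\sum_{a\in\sA}\sum_{b,k}e^{-i\langle M,X\rangle}F_a(k+b)\overline{F_a(k)}.
\]
Integrating against nonnegative majorants with small Fourier support, we get for $|I|=1/J$, $r\geq0$ and $f=|f_1|+|f_2|$
\begin{equation}\label{eq:majorant}
   \int_I\avg_{|M|\leq r}\Phi(tQ+M)\,dt\lesssim J^{-1}\,\Sigma_J\bigl[a\in\sA,\ r|a||b|\leq1\bigr].
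\end{equation}

\section{The case of a fixed torus}\label{sect:fixed}
\noindent
By \eqref{eq:majorant} with $r=0$, Theorem~\ref{thm:str} is a consequence of part (iv) of the next proposition.

\begin{prop}\label{prop:count}
  Let $Q$ be admissible, $J\geq1$, $0<\delta\leq1$, $N\geq2$ and $L=\log N$. Let $f\geq0$ be supported in a ball of radius $N$, with $\|f\|=1$.
  \begin{enumerate}
  \item If $\sA$ is a sector of aperture $\delta$, then $\Sigma_J[a\in\sA]\lesssim L^4(\delta J+J^{1/2})$.
  \item $\Sigma_J\bigl[\,|b|\leq\delta|a|\,\bigr]\lesssim L^5(\delta^{1/2}J+J^{1/2})$.
  \item Assign to each $a\neq0$ at most $D$ segments $S=\{mv:m\in\Z,\ |m|\leq m_S\}$, $v\in\Z^2$, with distinct directions, all contained in $\{b:|b|\lesssim|a|,\ |Q(a,b)|\leq J\}$. Then
\[
   \sum_a\sum_S\sum_{b\in S}\Pi_f(a,b)\lesssim\delta^{-1}D+L^5\bigl(\delta^{1/2}J+\delta^{-1/2}J^{1/2}\bigr).
\]
  \item $\Sigma_J\lesssim J+L$.
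  \end{enumerate}
\end{prop}

If the sums are restricted to $|a|,|b|\leq N$, the support condition can be dropped: decompose $\Z^2$ into squares of side $N$.

In this section lengths, angles and $a\cdot b=Q(a,b)$ refer to $Q$. This affects only constants. We may assume that $N$ is large.

The proof rests on a localization lemma. Fix orthonormal coordinates. For $\mathbf s=(s_1,s_2)$ with $s:=\min s_i\geq\frac12\max s_i$, let $\gamma_{\mathbf s}$ be the multiple of $e^{-s_1k_1^2-s_2k_2^2}$ with norm one in $L^2(\R^2)$. Put $f_\xi(k)=f(k)\gamma_{\mathbf s}(k-\xi)$, so that $\int\|f_\xi\|^2\,d\xi=1$. With the positive definite function $K(x)=(1-|x|/2J)_+$ define
\[
   w_{\mathbf s}(a,b):=K(a\cdot b)\int_{\R^2}\frac{\Pi_{f_\xi}(a,b)}{\|f_\xi\|^2}\,d\xi .
\]

\begin{lemma}\label{lem:loc}
  \begin{enumerate}
  \item For $\mathbf s'=(s_1,2s_2)$ we have
\[
   \sum_bw_{\mathbf s}(a,b)\leq e^{s_2a_2^2}\sum_bw_{\mathbf s'}(a,b),\qquad
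   w_{\mathbf s}(a,b)\leq e^{s_2(a_2^2+b_2^2)}w_{\mathbf s'}(a,b).
\]
  Moreover, $K(a\cdot b)\Pi_f(a,b)\lesssim w_{(N^{-2},N^{-2})}(a,b)$.
  \item $w_{\mathbf s}(a,b)=w_{\mathbf s}(b,a)\leq e^{-s|a|^2/2}$.
  \item $w_{\mathbf s}(a,0)\leq p_s(a)$, where $\sum_ap_s(a)\lesssim1$ and $p_s$ does not depend on the choice of coordinates.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) Let $\varphi$ be the $L^2(\R)$-normalized multiple of $e^{-s_2y^2}$. For $g\geq0$ put $g_\eta(k)=g(k)\varphi(k_2-\eta)$. Then
\[
   g(k)g(k+a)=e^{s_2a_2^2/2}\int_\R g_\eta(k)g_\eta(k+a)\,d\eta .
\]
  For fixed $a$, the expression $\sum_{k,b}K(a\cdot b)F(k)F(k+b)$ is the square of a seminorm of $F$. Since $\int\|g_\eta\|^2d\eta=\|g\|^2$, the inequalities of Minkowski and Cauchy--Schwarz give
\[
   \sum_bK(a\cdot b)\frac{\Pi_g(a,b)}{\|g\|^2}\leq e^{s_2a_2^2}\sum_bK(a\cdot b)\int\frac{\Pi_{g_\eta}(a,b)}{\|g_\eta\|^2}\,d\eta .
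\]
  For the product over the four vertices of one parallelogram we have
  $(\prod g)^{1/2}=e^{s_2(a_2^2+b_2^2)/2}\int(\prod g_\eta)^{1/2}d\eta$. By Cauchy--Schwarz, the last display therefore also holds term by term, with the factor $e^{s_2(a_2^2+b_2^2)}$. Now take $g=f_\xi$ and integrate in $\xi$, using
\[
   \gamma_{\mathbf s}(k-\xi)\varphi(k_2-\eta)=\kappa(\xi_2-\eta)\,\gamma_{\mathbf s'}\bigl(k-(\xi_1,\tfrac{\xi_2+\eta}2)\bigr),\qquad\int\kappa^2=1.
\]
  The last claim follows from two applications of the termwise bound, starting with $g=f$, because only $|a|,|b|\leq2N$ occur.

  (ii) Use $\Pi_{f_\xi}(a,b)\leq\|f_\xi\|^2\sum_kf_\xi(k)f_\xi(k+a)$ and integrate in $\xi$.

  (iii) Rescale so that $s=1$, and fix a grid of unit squares independent of the coordinates. Let $\mu(k)$ be the sum of $f^2$ over the square containing $k$. Then $\|f_\xi\|^2\gtrsim\mu(k)\gamma_{\mathbf s}(k-\xi)^2e^{-C|k-\xi|}$ for every $k$. Taking the geometric mean of this bound at $k$ and at $k+a$, we get
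\[
   w_{\mathbf s}(a,0)\lesssim e^{-|a|^2/4}\sum_k\frac{f(k)^2f(k+a)^2}{\mu(k)^{1/2}\mu(k+a)^{1/2}} .
\]
  The sum over $a$ of the right hand side is bounded by the sum over pairs of squares $\sum_{q,q'}\mu(q)^{1/2}\mu(q')^{1/2}e^{-\operatorname{dist}(q,q')^2/4}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
  \emph{The iteration.} Let $\delta\leq1/L$. Start with $\mathbf s_0=(N^{-2},N^{-2})$ and double the second and the first entry in turn. After $m_1\approx L$ steps both entries exceed $N$. Let $\sA_m$ and $\sB_m$ be the sets of nonzero vectors making an angle at most $\delta(1+m/m_1)$ with the first and the second axis, respectively. Put
\[
   \sZ_m:=\{(a,b):a,b\neq0,\ a\in\sA_m\text{ or }b\in\sB_m\},\qquad W_m:=\sum_{\sZ_m}w_{\mathbf s_m}.
\]
  Consider a step in which the second entry $s$ is doubled. The other steps are symmetric. By Lemma~\ref{lem:loc}(ii), the pairs with $s|a|^2\geq20L$ contribute $O(N^{-1})$ to $W_m$. For all other $a\in\sA_{m+1}$ we have $sa_2^2\lesssim\delta^2L\leq1/L$, and we apply the first inequality of Lemma~\ref{lem:loc}(i). The pairs in $\sZ_m$ with $a\notin\sA_{m+1}$ have $b\in\sB_m$, so their angle differs from a right angle by at least $\delta/m_1$. Those with $K(a\cdot b)\neq0$ thus belong to
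\[
   \sD:=\{(a,b):b\in\sB_{m_1},\ 0<|a||b|\leq R,\ |a\cdot b|\leq2J\},\qquad R:=CJL/\delta .
\]
  If $sR^2\leq1/L$, we apply the second inequality of Lemma~\ref{lem:loc}(i) to them. Apart from the terms with $b=0$, the two inequalities produce disjoint subsets of $\sZ_{m+1}$. Consequently,
\begin{equation}\label{eq:iteration}
   W_m\leq\Bigl(1+\frac CL\Bigr)W_{m+1}+C\sum_{a\in\sA_{m_1}\cup\sB_{m_1}}p^{(m)}(a)+\frac CN+D_m .
\end{equation}
  Here $p^{(m)}$ comes from Lemma~\ref{lem:loc}(iii), $D_m=0$ if $sR^2\leq1/L$, and $D_m=\sum_{\sD}w_{\mathbf s_m}$ otherwise. The product of all the factors $1+C/L$ is bounded.

  \emph{Proof of (i).} We claim that for $g\geq0$ supported in a ball of radius $N$
\begin{equation}\label{eq:degenerate}
   \sum_{\sD}\Pi_g\lesssim L^{3/2}(\delta J+J^{1/2})\|g\|^4 .
\end{equation}
  By \eqref{eq:convex} there are $O(\delta J+J^{1/2})$ vectors $b\in\sB_{m_1}$ with $|b|\leq J^{1/2}$, and \eqref{eq:schur} handles these. Now let $|b|\approx B\geq J^{1/2}$, and cut the plane into vertical strips $Y$ of width $\delta B$. If $k\in Y$, then $k+b$ lies in a fixed dilate $Y^*$ of $Y$. Given $b$, $k$ and a strip $Y'$, the vectors $a$ with $(a,b)\in\sD$ and $k+a\in Y'$ lie in a convex set of area $O(\delta J)$ and diameter
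\[
   \lesssim\min\{\delta B+J/B,\ R/B\}\lesssim(JL)^{1/2}.
\]
  By \eqref{eq:convex}, Schur's test, and Cauchy--Schwarz in $b$, the terms with $k\in Y$ and $k+a\in Y'$ contribute $\lesssim(\delta J+(JL)^{1/2})\|1_{Y^*}g\|^2\|1_{Y'^*}g\|^2$. Summing over $Y$, $Y'$ and $O(L)$ dyadic values of $B$ proves \eqref{eq:degenerate}.

  Applying \eqref{eq:degenerate} to $g=f_\xi$ bounds $D_m$. Also $W_{m_1}\lesssim1$ by Lemma~\ref{lem:loc}(ii). So \eqref{eq:iteration} gives $W_0\lesssim L^{5/2}(\delta J+J^{1/2})$. If the first axis is chosen in $\sA$, then $\Sigma_J[a\in\sA]\lesssim1+W_0$. This proves (i) for $\delta\leq1/L$. A wider sector is a union of $O(\delta L)$ sectors of aperture $1/L$.

  \emph{Proof of (ii).} By \eqref{eq:schur}, the vectors $|b|\leq\delta^{1/4}J^{1/2}$ contribute $O(1+\delta^{1/2}J)$. Let $|b|\approx B\geq\delta^{1/4}J^{1/2}$ and cut the plane into squares of side $B$. Since $|a|\gtrsim B/\delta$, the squares $q\ni k$ and $q'\ni k+a$ determine the direction of $a$ up to $O(\delta)$. The angle between $b$ and $a^\perp$ is $O(\delta J/B^2)=O(\delta^{1/2})$. Hence $b$ lies in a sector of aperture $O(\delta^{1/2})$ that depends only on $q,q'$. For each $b$ in this sector apply the first inequality in \eqref{eq:blocks}, with $x(k)=b\cdot k$, to the restrictions of $f(k)f(k+b)$ to $q$ and $q'$. By (i), the pair $q,q'$ contributes
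  $\lesssim L^4(\delta^{1/2}J+J^{1/2})\|1_{Cq}f\|^2\|1_{Cq'}f\|^2$. Now sum over $q$, $q'$ and $B$.

  \emph{Proof of (iii).} Apply the second inequality in \eqref{eq:blocks} to $f(k)f(k+a)$ on each coset of $\Z v$. At the cost of a factor $\delta^{-1}$, this replaces $m_S$ by $\delta m_S$. The terms $b=0$ then sum to at most $D$. The others sum to at most $\Sigma_{\delta J}[\,|b|\lesssim\delta|a|\,]$, and we use (ii). If $\delta J<1$, the claim already follows from (i).

  \emph{Proof of (iv).} By symmetry we may assume $|b|\leq|a|$. For $a\neq0$, the set of such $b$ with $|a\cdot b|\leq J$ is convex, symmetric and of area $O(J)$. So it contains $O(J)$ lattice points, or its lattice points form one segment. By \eqref{eq:schur} and (iii) with $\delta=J^{-1/2}$,
\begin{equation}\label{eq:weak}
   \Sigma_J\lesssim J+L^5J^{3/4}.
\end{equation}
  By \eqref{eq:blocks} it suffices to prove (iv) for $J=L$. Take $\delta=1/L$ and $O(L)$ coordinate systems with $\delta$-spaced axes. Every pair of nonzero vectors belongs to $\sZ_0$ for at least one of these systems, and to $\sZ_{m_1}$ for $O(1)$ of them. Run the iteration up to a step $m$ with $\mathbf s_m=(s,s)$ and $s\approx L^{-7}$, chosen so that all the terms $D_{m'}$, $m'<m$, vanish. Neither $w_{(s,s)}$ nor the $p^{(m')}$ depend on the coordinates. Summing \eqref{eq:iteration} over the systems and over the steps, we therefore get
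\[
   \Sigma_J\lesssim L+\sum_{a,b}w_{(s,s)}(a,b).
\]
  By Lemma~\ref{lem:loc}(ii) the last sum can be restricted to $|a|,|b|\lesssim L^4$. Then \eqref{eq:weak}, applied to $f_\xi$ with $CL^4$ in place of $N$, bounds it by $C(L+(\log L)^5L^{3/4})\lesssim L$.
\end{proof}

\section{The case of a variable torus}\label{sect:variable}
\noindent
In this section constants may depend on $T\geq1$, except in Lemma~\ref{lem:avstr}. Fix a smooth $\beta$ on $\sM$, supported in $\{\frac12\leq|\zeta|\leq2\}$, with $\sum_{\lambda\in2^\Z}\beta(\zeta/\lambda)=1$ for $\zeta\neq0$. For finitely supported unit vectors $f_1,f_2,f_3\in\ell^2$ and $P>0$ let
\begin{gather*}
   G_P(t,Q)(k):=\sum_{a,b}\beta\Bigl(\frac{tX}P\Bigr)e^{it\langle Q,X\rangle}f_1(k+a)\overline{f_2(k+a+b)}f_3(k+b),\\
   G_P^*(Q):=\sup_{I\subseteq[0,T]}\Bigl\|\int_IG_P(t,Q)\,dt\Bigr\|,
\end{gather*}
where $I$ runs over intervals. Thus $G_P$ is the part of the nonlinearity that has frequency $P$ in the variable $Q$.

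\begin{prop}\label{prop:gain}
  We have $G_P^*\lesssim P$ on $\sM$. There are absolute constants $c,C>0$ such that for every admissible cube $\Omega$ of side $1/P_0$
\[
   \Bigl(\avg_{Q\in\Omega}G_P^*(Q)^2\Bigr)^{\frac12}\lesssim\log^C(2+P)\,\min\Bigl\{1,\frac{P_0}P\Bigr\}^c .
\]
\end{prop}

The proof needs two lemmas. The first is a Strichartz estimate without any restriction on the frequencies.

\begin{lemma}\label{lem:avstr}
  Let $P\geq2$, $\|f\|=1$, and let $I\subset[0,\infty)$ be an interval. Then
\[
   \avg_{|Q'-Q|\leq1/P}\|e^{it\Delta_{Q'}}f\|_{L^4(I\times\T^2)}^4\lesssim
   \begin{cases}1+|I|\log P&\text{if $Q$ is admissible,}\\P+|I|&\text{for all $Q\in\sM$.}\end{cases}
\]
\end{lemma}
\begin{proof}
  Majorize the average by a weight with Fourier support in a ball of radius $P$. A term with $X\neq0$ then survives only for $t\leq P/|X|$. Since $\sum_{0<|b|\leq|a|}|a|^{-1}|b|^{-1}\lesssim1$ for each $a$, we have
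\begin{equation}\label{eq:crude}
   \sum_{a,b\neq0}\frac{\Pi_{|f|}(a,b)}{|a||b|}\lesssim1,
\end{equation}
  and the second bound follows. So in the first bound we may take $P$ large.

  For $t\geq P^{-3}$, the average of a nonnegative function of $tQ'$ is controlled by its average at $tQ'+M$ over $|Q'-Q|\leq2/P$ and $|M|\leq P^{-4}$. By \eqref{eq:majorant}, only the terms with $X=0$ or $|a|,|b|\leq P^4$ remain, and Proposition~\ref{prop:count}(iv) applies.

  For $t\leq P^{-3}$ we use the majorant $e^{-P^6t^2}P^3e^{-P^2|Q'-Q|^2}$. This gives
\[
   \sum_{a,b}\lambda^{-1}e^{-Q(a,b)^2/\lambda^2}\,\Pi_{|f|}(a,b),\qquad\lambda^2=P^6+\frac{|X|^2}{4P^2}.
\]
  It suffices to show that, for fixed $a$, the sum of the coefficients over $|b|\leq|a|$ is bounded. We count the $b$ with $|Q(a,b)|\leq m\lambda$, $m\geq1$, by \eqref{eq:convex}. If $|a||b|\leq P^4$, then $\lambda\approx P^3$ and $|b|\leq P^2$, and there are $O(m\lambda)$ such $b$. If $|b|\approx B$ and $|a|B\geq P^4$, then $\lambda\approx|a|B/P$ and $|a|\gtrsim P^2$. The number of such $b$, divided by $\lambda$, is $O(mB/|a|+P/|a|)$. Its sum over dyadic $B\lesssim|a|$ is $O(m)$.
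\end{proof}

\begin{lemma}\label{lem:resonant}
  Let $f_1,f_2,f_3\geq0$ be unit vectors supported in a ball of radius $N\geq2$, and $L=\log N$. Let $\Omega$ be an admissible cube of side $1/P_0$, and let $H,J\geq1$ and $Y\gtrsim HP_0$. Partition the directions into sectors $\sigma$ of aperture $\approx H^{-1/4}$, and set
\[
   F_\sigma(Q)(k):=\sum_{\substack{a\in\sigma,\ |b|\leq|a|,\ Y\leq|a||b|\leq2Y\\|Q(a,b)|\leq J}}f_1(k+a)f_2(k+a+b)f_3(k+b).
\]
  Then $\sum_\sigma\avg_{Q\in\Omega}\|F_\sigma(Q)\|^2\lesssim L^6J^4H^{-1/50}$.
\end{lemma}
\begin{proof}
  By duality and Proposition~\ref{prop:count}(iv), $\|\sum_\sigma F_\sigma\|\lesssim JL$. So we may assume that $H$ is large and $J\leq H^{1/100}$. Let $Q_0$ be the center of $\Omega$, $H'=Y/P_0\gtrsim H$ and $D=H^{1/8}$. If $|a||b|\approx Y$, then
\begin{equation}\label{eq:prob}
   \avg_{Q\in\Omega}1_{|Q(a,b)|\leq2J}\lesssim\frac J{H'}\,1_{|Q_0(a,b)|\leq CH'} .
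\end{equation}
  Let $B(a)$ be the set of $b\in\Z^2$ with $|b|\leq\min\{|a|,2Y/|a|\}$, and let $B(a,Q)$ be the subset where $|Q(a,b)|\leq J$. Call $a$ \emph{poor} for $Q$ if $\#B(a,Q)\leq D$, and \emph{rich} otherwise. Split $F_\sigma=F_\sigma^p+F_\sigma^r$ accordingly, and write $h_a(k)=f_3(k)f_2(k+a)$.

  For poor $a$ we use Cauchy--Schwarz in $b$ and then \eqref{eq:prob}. By Minkowski's inequality in $a$,
\[
   \Bigl(\avg_\Omega F^p_\sigma(Q)(k)^2\Bigr)^{\frac12}\lesssim\Bigl(\frac{DJ}{H'}\Bigr)^{\frac12}\sum_{a\in\sigma}f_1(k+a)\Bigl(\sum_{|Q_0(a,b)|\leq CH'}h_a(k+b)^2\Bigr)^{\frac12}.
\]
  Pair the sum on the right with a unit vector $g\geq0$, which we may take supported in the concentric ball of radius $3N$. For each $a$, group the $k$ according to the integer part of $Q_0(a,k)/H'$, and apply Cauchy--Schwarz in $a$ and in the groups. The result is at most a constant times $(\sum_{a\in\sigma}\|h_a\|^2)^{1/2}\,\Sigma_{H'}[a\in\sigma]^{1/2}$, where $\Sigma_{H'}$ is formed with $Q_0$ and $g+f_1$. Since $\sum_a\|h_a\|^2=1$, Proposition~\ref{prop:count}(i) gives
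\[
   \sum_\sigma\avg_\Omega\|F^p_\sigma\|^2\lesssim\frac{DJ}{H'}L^4\bigl(H^{-1/4}H'+H'^{1/2}\bigr)\lesssim JL^4H^{-1/8}.
\]

  If $a$ is rich, then $B(a,Q)$ is a segment by \eqref{eq:convex}. Only those $a$ matter for which it contains some $b$ with $|a||b|\geq Y$. Call them \emph{active}. By duality, the first inequality in \eqref{eq:blocks} along lines, and Proposition~\ref{prop:count}(iv),
\[
   \sum_\sigma\|F^r_\sigma\|^2\leq\Bigl\|\sum_\sigma F^r_\sigma\Bigr\|^2\lesssim JL\sum_{a\text{ active}}\ \sum_{b\in B(a,Q)}\Pi_{f_2+f_3}(a,b).
\]
  For active $a$ let $v$ be a primitive vector of the segment. Enlarge the segment to $S=B(a)\cap\Z v$, which is at most twice as long. An endpoint $b$ of $S$ satisfies $|a||b|\approx Y$ and $|Q(a,b)|\leq2J$. By \eqref{eq:prob}, a given pair $(a,S)$ therefore occurs for a proportion $O(J/H')$ of $\Omega$, and only if $|Q_0(a,\cdot)|\lesssim H'$ on $S$. As $\#S>D$, this forces $|v|\lesssim|a|/D$ and $|Q_0(a,v)|\lesssim H'/D$. By \eqref{eq:convex} there are $O(1+H'/D^2)$ such primitive $v$. Proposition~\ref{prop:count}(iii) with $\delta=1/D$ now yields
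\begin{align*}
   \sum_\sigma\avg_\Omega\|F^r_\sigma\|^2&\lesssim\frac{J^2L^6}{H'}\Bigl(D+\frac{H'}{D^{1/2}}+(DH')^{1/2}\Bigr)\lesssim J^2L^6H^{-1/16}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
  The first claim follows from \eqref{eq:crude}, since $\int|\beta(tX/P)|\,dt\lesssim P/|X|$. So let $P$ be large and $L=\log P$. Writing $\beta(\zeta)=\int\check\beta(M)e^{i\langle M,\zeta\rangle}dM$, we have for every unit vector $f_0$
\begin{equation}\label{eq:physical}
   \langle G_P(t,Q),f_0\rangle=\int\check\beta(M)\int_{\T^2}\overline{u_0}u_1\overline{u_2}u_3\,dx\,dM,\quad u_j=e^{it\Delta_{Q+M/P}}f_j .
\end{equation}
  Here $a$ is the frequency of $\overline{u_0}u_1$ and of $u_2\overline{u_3}$, and $b$ is that of $\overline{u_1}u_2$. For admissible $Q$, Lemma~\ref{lem:avstr} and the rapid decay of $\check\beta$ give
\begin{equation}\label{eq:weighted}
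   \int|\check\beta(M)|\,\|u_j\|_{L^4([0,T]\times\T^2)}^4\,dM\lesssim L .
\end{equation}
  Thus $G_P^*\lesssim L$ on $\Omega$, and we may assume that $H:=P/P_0$ is large. After subdividing $\Omega$ and halving $c$, we may also assume $P_0\geq P^{1/2}$.

  Let $\avg^*$ denote integration against $P_0^3(1+P_0|Q-Q_0|)^{-100}dQ$, where $Q_0$ is the center of $\Omega$. This weight absorbs the shifts by $M/P$ in \eqref{eq:physical}. To bound such an average up to an error $O(1/P)$, it is enough to bound the mean over every admissible cube of side $1/P_0$. Indeed, the remaining cubes have total weight $O(P^{-48})$, and all quantities below have mean $O(P^{20})$ over any cube of side $1/P_0$. Let $h\approx H^{-1/1000}$ be dyadic.

  \emph{Step 1: intervals in $[0,h]$.} Let $\tau<h$ be dyadic, $t\in[\tau,2\tau]$ and $R_\tau=(P/\tau)^{1/2}$. Let $\chi_\tau$ be a standard cutoff that equals $1$ for $|a|\leq R_\tau/8$ and vanishes for $|a|\geq R_\tau/4$. On the support of $\beta(tX/P)$ we have
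\[
   1=(1-\chi_\tau(a))+\chi_\tau(a)(1-\chi_\tau(b)).
\]
  In \eqref{eq:physical}, the factor $\chi_\tau(a)$ amounts to integrating simultaneous translations of $u_0$ and $u_1$ against a measure of bounded mass. We apply Cauchy--Schwarz, and \eqref{eq:weighted} to the two factors which do not carry $1-\chi_\tau$. Then we average the other two factors in $Q$ by \eqref{eq:majorant} with $r\approx\tau/P_0$, a bound which is insensitive to translations. It follows that the mean of $\sup_{I\subseteq[0,h]}\|\int_IG_P\|^2$ is controlled by $L$ times sums of the form
\[
   \sum_{\tau<h}\tau\,\Sigma_{1/\tau}\bigl[\,|a|\geq R_\tau/8,\ |a||b|\lesssim P_0/\tau\,\bigr].
\]
  The terms $b=0$ give $O(h)$. In all other terms $0<|b|\lesssim|a|/H$. If $\tau\geq P^{-2}$, then $|a|\lesssim P^3$, and by Proposition~\ref{prop:count}(ii) these $\tau$ give $O(L^6(H^{-1/2}+h^{1/2}))$. If $\tau<P^{-2}$, fix $a$. By \eqref{eq:convex}, $\tau$ times the number of $b\neq0$ is
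\[
   \lesssim\frac{P_0}{\tau|a|^2}+\frac{P_0}{|a|}\lesssim\frac{P_0}{\tau|a|^2}+\frac{P_0\tau^{1/2}}{P^{1/2}} .
\]
  The sum of this over $P/|a|^2\lesssim\tau<P^{-2}$ is $O(1/H)$. Altogether, Step~1 contributes $O(L^7h^{1/2})$ to the mean square.

  \emph{Step 2: orthogonality in $Q$.} For $t\in[h/2,T]$ only $0<|a|,|b|\lesssim P^2$ occur. Decomposing the output frequency into squares of side $P^2$ and summing in $\ell^2$, we may assume that $f_0,\dots,f_3$ are supported in a ball of radius $N\approx P^2$. In particular $\|G_P\|\lesssim P^4$ everywhere.

  Let $G_\sigma$ be the part of $G_P$ with $a\in\sigma$, for sectors as in Lemma~\ref{lem:resonant}. We claim that for bounded $\psi$ supported in $[h/2,T]$
\begin{equation}\label{eq:orth}
   \avg_\Omega\Bigl\|\int\psi\,G_P\,dt\Bigr\|^2\lesssim\sum_\sigma{\avg}^*\Bigl\|\int\psi\,G_\sigma\,dt\Bigr\|^2 .
\end{equation}
  Multiply $\int\psi G_\sigma\,dt$ by a Schwartz function adapted to $\Omega$, at least $1$ on $\Omega$, with Fourier support in a ball of radius $P_0$. A point $\zeta$ in the $Q$-spectrum of the product is within $P_0$ of some $tX$ with $a\in\sigma$ and $|tX|\approx P$. The form $X$ vanishes on $a^\perp$. Hence $|\zeta(\theta)|\lesssim|\zeta|/H$ for a unit vector $\theta\in\sigma^\perp$. For any nonzero binary form $\zeta$, the unit vectors with this property lie in $O(1)$ arcs of length $O(H^{-1/2})$. So the spectra have bounded overlap, and \eqref{eq:orth} follows from Plancherel's theorem. The same proof applies if the pairs $(a,b)$ are restricted to a set that does not depend on $Q$.

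  \emph{Step 3: short intervals.} Let $I$ run over the dyadic intervals of length $1/J\leq h$ in $[h/2,T]$. By \eqref{eq:physical}, $\|\int_IG_\sigma\|^2$ is bounded by an average over $M$ of
\[
   \|P_\sigma(u_2\overline{u_3})\|_{L^2(I\times\T^2)}^2\ \sup_{f_0}\|P_\sigma(\overline{u_0}u_1)\|_{L^2(I\times\T^2)}^2 .
\]
  For an admissible form, the second factor is $O(L^4(H^{-1/4}+J^{-1/2}))$ by \eqref{eq:majorant} and Proposition~\ref{prop:count}(i). The sum of the first factor over $I$ and $\sigma$ is $O(L)$ by Theorem~\ref{thm:str}. So \eqref{eq:orth} gives $\avg_\Omega\sum_I\|\int_IG_P\|^2\lesssim L^5h^{1/2}$. For $J\geq P^{20}$ we use the trivial bound $O(P^8/J)$ instead. Every interval is a union of dyadic intervals, at most two of each length. Hence the intervals in $[h/2,T]$ of length at most $h$ contribute $O(L^7h^{1/2})$ to the mean square.

  \emph{Step 4: long intervals.} Take a smooth partition of unity on $[h,T]$ by $O(1/h)$ bump functions $\psi$, adapted to intervals of length at most $h$, and comparable to $h$, in $[h/2,T]$. For $I\subseteq[h,T]$, $\int_IG_P$ is a sum of some of the $\int\psi G_P$ and of $O(1)$ boundary terms, which are controlled by Step~3. Integration by parts gives
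\[
   \Bigl|\int\psi(t)\beta(tX/P)e^{2itQ(a,b)}\,dt\Bigr|\lesssim h\sum_{J\geq1/h\text{ dyadic}}(hJ)^{-10}\,1_{|Q(a,b)|\leq J}.
\]
  For fixed $\psi$, the product $|a||b|$ is confined to $O(1)$ ranges $[Y,2Y]$ with $Y\gtrsim P$. By the symmetry between $f_1$ and $f_3$ we may assume $|b|\leq|a|$. We first apply \eqref{eq:orth}, then take absolute values and use Lemma~\ref{lem:resonant}. Summing over $J$ and $\psi$, we find that the root mean square of $\sum_\psi\|\int\psi G_P\|$ is $O(L^3h^{-2}H^{-1/100})$. By the choice of $h$, the proof is complete.
\end{proof}

\section{The nonlinear problem}\label{sect:nonlinear}
\noindent
For $v=e^{-it\Delta_Q}u$, equation \eqref{eq:nls} reads $i\partial_tv=\pm\sN_Q(v)$, where $\sN_Q(v)=\sN_Q(v,v,v)$ and
\[
   \sN_Q(v_1,v_2,v_3)(k):=\sum_{a,b}e^{it\langle Q,X\rangle}v_1(k+a)\overline{v_2(k+a+b)}v_3(k+b).
\]
For $n\geq2$ let $j_n=\lceil An\log n\rceil$, where the absolute constant $A$ is fixed in Lemma~\ref{lem:gainV}. Bisecting $\sK$ $j_n$ times in each direction partitions it into \emph{$n$-cubes}. Fix a smooth probability density supported in $\sK$, and let $\rho_n$ be its rescaled copy in the $n$-cube containing $Q$. Define
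\[
   \sN_n:=\int\rho_n(Q')\,\sN_{Q'}\,dQ',\qquad\|v\|_{S_n(I)}^4:=\int\rho_n(Q')\,\|e^{it\Delta_{Q'}}v(t)\|_{L^4(I\times\T^2)}^4\,dQ' .
\]
Both depend on $Q$ only through its $n$-cube. Put $\sD_n:=\sN_n-\sN_{n-1}$ and $A_n(I):=1+|I|\,n\log n$. Let $\sI$ denote integration in time from the left endpoint of $I$.

Let $\var_p$ be the $p$-variation of an $\ell^2$-valued function. Let $V(I)$ be the space of continuous functions with the norm $\|v\|_{V(I)}=\|v(\inf I)\|+\var_{3/2}v$. We use the following decomposition \cite[Proposition~2.5]{HHK09}: if $\|v\|_{V(I)}\leq1$, then
\begin{equation}\label{eq:steps}
   v=\sum_{\nu\geq0}v^\nu,\quad\sup_t\|v^\nu\|\lesssim2^{-\nu},\quad v^\nu\text{ a step function with }O(2^{3\nu/2})\text{ steps.}
\end{equation}
Lemma~\ref{lem:avstr} gives $\|v^\nu\|_{S_n(I)}\lesssim A_n(I)^{1/4}2^{-5\nu/8}$. This proves the first of the estimates
\begin{equation}\label{eq:basic}
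  \begin{gathered}
   \|v\|_{S_n(I)}\lesssim A_n(I)^{\frac14}\|v\|_{V(I)},\\
   \var_{4/3}\sI\sN_n(v_1,v_2,v_3)\lesssim A_n(I)^{\frac14}\prod_{j=1}^3\|v_j\|_{S_n(I)} .
  \end{gathered}
\end{equation}
The second follows by testing each increment against a constant vector, and using H\"older's inequality and Lemma~\ref{lem:avstr}. Since $\|v\|_{S_n(I)}^4=\int_I\langle\sN_n(v),v\rangle\,dt$, pairing with \eqref{eq:steps} also gives
\begin{equation}\label{eq:young}
   \bigl|\|v\|_{S_n(I)}^4-\|v\|_{S_{n-1}(I)}^4\bigr|\lesssim\|\sI\sD_n(v)\|_{V(I)}\|v\|_{V(I)} .
\end{equation}

\begin{lemma}\label{lem:gainV}
  If $A$ is large enough, the following holds for all $m$ that are large in terms of $T$. Let $m/2\leq r\leq m-2$, let $\Omega$ be an $r$-cube and $I\subseteq[0,T]$, and let $v_1,v_2,v_3\in V(I)$ be independent of $Q$. Then
\[
   \Bigl(\avg_{Q\in\Omega}\|\sI\sD_m(v_1,v_2,v_3)\|_{V(I)}^2\Bigr)^{\frac12}\leq m^{-(m-r)}\prod_{j=1}^3\|v_j\|_{V(I)} .
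\]
\end{lemma}
\begin{proof}
  Let $H=2^{j_{m-1}-j_r}$ and $\|v_j\|_{V(I)}=1$. First let the $v_j$ be constant in time and, by density, finitely supported. Write $\rho_m-\rho_{m-1}$ as a telescoping sum over the intermediate bisections. The term of scale $P=2^j$, $j_{m-1}<j\leq j_m$, has Fourier transform $e^{i\langle Q,\zeta\rangle}\mu_Q(\zeta/P)$, where $\mu_Q$ stays in a bounded set of Schwartz functions and $\mu_Q(0)=0$. Hence for $\lambda\in2^\Z$
\[
   \mu_Q(\zeta)\beta(\zeta/\lambda)=\beta(\zeta/\lambda)\int\omega(M)e^{i\langle M,\zeta\rangle/\lambda}dM,\quad|\omega(M)|\lesssim\frac{\min\{\lambda,\lambda^{-1}\}}{(1+|M|)^{100}},
\]
  uniformly in $Q$. So the integral of this term over any interval is bounded by
\[
   C\sum_\lambda\min\{\lambda,\lambda^{-1}\}\int G_{\lambda P}^*\Bigl(Q+\frac M{\lambda P}\Bigr)\frac{dM}{(1+|M|)^{100}} .
\]
  We use the first part of Proposition~\ref{prop:gain} for $|M|\gtrsim\lambda P$ and the second part otherwise. It follows that the supremum over intervals of $\|\int\sD_m(v_1,v_2,v_3)\|$ has root mean square $O(j_m^CH^{-c})$.

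  For general $v_j$, cut the sums \eqref{eq:steps} at $2^\nu\approx H^{c/3}$. The three initial parts are bounded and are constant on each of $O(H^{c/2})$ intervals, so they contribute $O(j_m^CH^{-c/2})$. Any term containing a tail is $O(j_mH^{-5c/24})$ by \eqref{eq:basic}. This bounds $\sup_t\|\sI\sD_m\|$. Since $\var_{3/2}\lesssim\sup^{1/9}\var_{4/3}^{8/9}$, \eqref{eq:basic} gives a bound $C_Tj_m^CH^{-c'}$ in $V(I)$, with absolute $C$ and $c'>0$. It remains to note that $\log_2H\geq\frac A2(m-r)\log\frac m2-1$.
\end{proof}

From now on $v_n$ denotes the solution of
\begin{equation}\label{eq:approx}
   i\partial_tv_n=\pm\sN_n(v_n),\qquad v_n(0)=\phi .
\end{equation}
By \eqref{eq:basic} and the usual contraction in $S_n(I)$, there is a unique maximal solution, locally in $V$. It conserves mass and depends on $\phi$ in a locally Lipschitz way. Let $\eta>0$ be a small constant, depending only on $\sK$, to be fixed below. If $\|\phi\|\leq\varepsilon_0$, with $\varepsilon_0$ small in terms of $\eta$, the same argument shows that $v_n$ is global, that it is Lipschitz in $\phi$ on bounded time intervals, and that
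\begin{equation}\label{eq:small}
   \|v_n\|_{V(I)}\leq\eta\qquad\text{whenever }|I|\leq1/(n\log n).
\end{equation}

We treat two cases together. In both, $n_0$ is a large integer.
\begin{itemize}
\item \emph{Local case:} $\phi$ is arbitrary, $T\leq1$, and $\tau_n:=T$ for all $n$.
\item \emph{Global case:} $\|\phi\|\leq\varepsilon_0$, $T\geq1$, $\tau_n:=0$ for $n\leq n_0$, and
\[
   \tau_n:=\min\bigl\{T,\tfrac1{10}(\log\log\log n-\log\log\log n_0)\bigr\}\quad\text{for }n>n_0 .
\]
\end{itemize}
Let $T_1=\max\{T,1\}$ and $h_n(I):=\|v_n\|_{S_n(I)}^4$. Put $E_2:=\sK$. Let $E_n$ be the set of $Q\in E_{n-1}$ for which $v_n$ exists on $[0,\tau_n]$ and
\begin{equation}\label{eq:good}
   \|v_n-v_{n-1}\|_{V([0,\tau_n])}<2^{-n},\qquad\sup_{I\subseteq[0,\tau_n]}|h_n(I)-h_{n-1}(I)|<n^{-5}.
\end{equation}
It is a union of $n$-cubes. In the global case $E_{n_0}=\sK$ trivially. In the local case we choose $T=T(\phi,n_0)$ so small that $E_{n_0}=\sK$ and $h_2([0,T])<1$. This is possible because only finitely many equations \eqref{eq:approx} are involved.

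\begin{prop}\label{prop:exclusion}
  If $n_0$ is large in terms of $T_1$ and an upper bound for $\|\phi\|$, then $|E_{n-1}\setminus E_n|\leq2^{-n}|\sK|$ for all $n>n_0$.
\end{prop}
\begin{proof}
  Let $n'=\lceil n/2\rceil$ and $n^*=\lceil n/\log^3n\rceil$. It suffices to bound the proportion of $E_{n-1}\setminus E_n$ in an $n'$-cube $\Omega\subseteq E_{n'}$.

  \emph{Step 1: a partition of $[0,\tau_n]$.} On $\Omega$ we have
\[
   h_{n'}([0,\tau_{n^*}])\leq h_{n^*}([0,\tau_{n^*}])+1\lesssim T_1\,n/\log^2n .
\]
  The first inequality follows from \eqref{eq:good}. The second follows from \eqref{eq:good} in the local case and from \eqref{eq:small} in the global case. Hence $[0,\tau_{n^*}]$ can be cut into at most $n/2$ intervals with
\[
   |I|\leq4T_1/n,\qquad h_{n'}(I)\leq\eta^2/(10T_1\log n).
\]
  In the global case we cut $[\tau_{n^*},\tau_n]$ into intervals of length at most $1/(n\log n)$. Since $\tau_n-\tau_{n^*}\leq(0.3+o(1))/\log n$, at most $n/2$ of them are needed.

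  We obtain consecutive intervals $I_l$, $1\leq l\leq l_0\leq n$, which depend only on $\Omega$ and satisfy $A_n(I_l)\leq5T_1\log n$. By \eqref{eq:good} on $[0,\tau_{n^*}]$, by \eqref{eq:small} on $[\tau_{n^*},\tau_n]$, and by \eqref{eq:basic}, we have for $n'\leq m<n$ and $Q\in E_m\cap\Omega$
\begin{equation}\label{eq:control}
  \begin{gathered}
   A_n(I_l)\|v_r\|_{S_{r'}(I_l)}^4\lesssim\eta^2\quad\text{for }n'\leq r,r'\leq m,\\
   \|v_m\|_{V(I_l)}\leq\Lambda:=\|\phi\|+1 .
  \end{gathered}
\end{equation}

  \emph{Step 2: a recursion in the mean.} Let $d_m=v_m-v_{m-1}$. Then
\[
   \pm i\partial_td_m=\bigl[\sN_m(v_m)-\sN_m(v_{m-1})\bigr]+\bigl[\sD_m(v_{m-1})-\sD_m(v_{m-2})\bigr]+\sD_m(v_{m-2}).
\]
  Put $x_{n',l}:=\Lambda$ and $x_{m,0}:=0$, and otherwise
\[
   x_{m,l}^2:=\avg_\Omega1_{E_m}\|d_m\|_{V(I_l)}^2,\qquad y_{m,l}^2:=\avg_\Omega1_{E_{m-2}}\|\sI\sD_m(v_{m-2})\|_{V(I_l)}^2 .
\]
  Let $n'+2\leq m<n$. By \eqref{eq:basic} and \eqref{eq:control}, on $E_m$ the two brackets contribute at most $C\eta\|d_m\|_{V(I_l)}$ and $C\eta\|d_{m-1}\|_{V(I_l)}$. Therefore
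\[
   x_{m,l}\leq2x_{m,l-1}+C\eta\,x_{m-1,l}+y_{m,l}.
\]
  Next write
\[
   \sD_m(v_{m-2})=\sD_m(v_{n'})+\sum_{n'<r\leq m-2}\bigl[\sD_m(v_r)-\sD_m(v_{r-1})\bigr].
\]
  Each bracket is a sum of three trilinear terms with one factor $d_r$. All their factors, and the function $1_{E_r}$, are constant on $r$-cubes. So for $n'+2\leq m\leq n$, Lemma~\ref{lem:gainV} gives
\[
   y_{m,l}\leq3\Lambda^2\sum_{r=n'}^{m-2}m^{-(m-r)}x_{r,l}\leq\sum_{r=n'}^{m-2}\eta^{m-r}x_{r,l}.
\]
  We also have $x_{n'+1,l}\leq2\Lambda$. If $\eta$ is small, induction on $m$ and $l$ shows that $x_{m,l}$ and $y_{m,l}$ are at most $2\Lambda\,4^l\eta^{(m-n'-1)/2}$. We fix $\eta$ so small that this implies $x_{n-1,l}+y_{n,l}\leq100^{-n}$ for large $n$. By Chebyshev's inequality, all $Q\in E_{n-1}\cap\Omega$ outside a set of measure $2^{-n}|\Omega|$ satisfy
\[
   \|d_{n-1}\|_{V(I_l)}+\|\sI\sD_n(v_{n-2})\|_{V(I_l)}\leq10^{-n}\quad\text{for every }l .
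\]

  \emph{Step 3: these $Q$ belong to $E_n$.} By \eqref{eq:basic}, $\|\sI\sD_n(v_{n-1})\|_{V(I_l)}\leq n10^{-n}$. Then \eqref{eq:young} gives
\begin{equation}\label{eq:hclose}
   \bigl|\|v_{n-1}\|_{S_n(I)}^4-h_{n-1}(I)\bigr|\leq n^210^{-n}\quad\text{for }I\subseteq I_l .
\end{equation}
  In particular $A_n(I_l)\|v_{n-1}\|_{S_n(I_l)}^4\lesssim\eta^2$. So the equation
\[
   \pm i\partial_td_n=\sN_n(v_{n-1}+d_n)-\sN_n(v_{n-1})+\sD_n(v_{n-1})
\]
  can be solved by contraction on $I_1,I_2,\dots$ in turn, with
\[
   \|d_n\|_{V(I_l)}\leq2\bigl(\|d_n(\inf I_l)\|+n10^{-n}\bigr)\leq2^{l+1}n10^{-n}.
\]
  Together with \eqref{eq:hclose}, this proves \eqref{eq:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
  Let $E=\bigcap_nE_n$, so that $|\sK\setminus E|\leq2^{-n_0}|\sK|$. In both cases $\tau_n=T$ for large $n$. For $Q\in E$, \eqref{eq:good} shows that $h_n([0,T])$ is bounded and that $v_n$ converges to a limit $v$, with
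\begin{equation}\label{eq:rate}
   \sup_{[0,T]}\|v-v_n\|\leq2^{-n}\qquad\text{as soon as }\tau_n=T .
\end{equation}
  Put $u_Q=e^{it\Delta_Q}v\in C([0,T],L^2)$. It conserves mass. With respect to the measure $\rho_n(Q')\,dQ'dt\,dx$, the functions $e^{it\Delta_{Q'}}v_n$ are bounded in $L^4$, and their distance to $u_Q$ in $L^2$ tends to zero. Hence $u_Q\in L^4([0,T]\times\T^2)$, and the distance in $L^3$ tends to zero as well. We can thus pass to the limit in each Fourier coefficient of the integrated form of \eqref{eq:approx}. So $u_Q$ solves \eqref{eq:nls}.

  Suppose that $\phi$ is smooth and that the classical solution exists on $[0,T']$, $T'\leq T$. The trilinear maps $\sN_n$ have norm at most one on $\ell^1$, and converge to $\sN_Q$ uniformly on compact sets. By Gronwall's inequality in $\ell^1$, $e^{it\Delta_Q}v_n$ converges to the classical solution, which therefore equals $u_Q$ on $[0,T']$. As $u_Q([0,T])$ is compact in $L^2$, the Gagliardo--Nirenberg inequality gives $\|u_Q(t)\|_{L^4}^4\leq C_\delta+\delta\|\nabla u_Q(t)\|^2$ for every $\delta>0$. For either sign, conservation of energy then bounds the $H^1$ norm independently of $T'$. A smooth solution persists while its $H^1$ norm is bounded \cite{BG80}. Hence $u_Q$ is the classical solution on all of $[0,T]$.

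  Now let $\phi_m\to\phi$ in $L^2$, and fix $n\geq n_0$ with $\tau_n=T$. The conditions that define $E_n$ and $T$ are finite in number and open with respect to the data. (In the global case we halve $\varepsilon_0$.) So for large $m$ the construction applies to $\phi_m$ with the same $T$ and $n_0$, and $E_n[\phi]\subseteq E_n[\phi_m]$. Proposition~\ref{prop:exclusion} gives $|E[\phi]\setminus E[\phi_m]|\leq2^{-n}|\sK|$. On $E[\phi]\cap E[\phi_m]$ the two solutions differ by at most $2^{1-n}+o(1)$ in $C([0,T],L^2)$, by \eqref{eq:rate} and the continuity of $\phi\mapsto v_n$. Since $n$ can be arbitrarily large, this proves convergence in measure. Taking $n_0$ large in the local case gives (i).

  In the global case $T$ does not depend on $n_0$. Letting $n_0\to\infty$ therefore gives a set of full measure. The bounds for $|\sK\setminus E|$ and in \eqref{eq:rate} are uniform in $\phi$, and all solutions have norm at most $\varepsilon_0$. So $\phi\mapsto(u_Q)_Q$ is a uniform limit of the Lipschitz maps $\phi\mapsto(e^{it\Delta_Q}v_n)_Q$, with values in $L^2(\sK,C([0,T],L^2))$. This proves (ii).
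\end{proof}

\begin{remark}
  Let $\mu$ be any Borel probability measure on $L^2(\T^2)$. By Fubini's theorem, for almost every $Q$ the problem \eqref{eq:nls} has a local solution for $\mu$-almost every $\phi$, which is global if the mass is small.
\end{remark}

\begin{remark}
  The full family of flat tori is needed for \eqref{eq:orth}. For diagonal forms the frequency dual to $Q$ is proportional to $(a_1b_1,a_2b_2)$, which does not determine the direction of $a$. We do not know whether Theorem~\ref{thm:wp} holds within the family of rectangular tori.
\end{remark}

\end{document}
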